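\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\tO}{\tilde{O}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\dist}{dist}

\title{Streaming Coresets of Offline Size for Every Additive Cost}
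\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider any problem whose cost is a sum of nonnegative terms, one for each input point. Merge-and-reduce turns an offline coreset for such a problem into a streaming coreset, at the price of a factor polylogarithmic in the stream length $n$. Starting with work of Cohen-Addad, Woodruff, and Zhou on Euclidean clustering, this price has been lowered for a few particular problems on inputs of bounded precision.

We remove the dependence on $n$ for all such problems at once. If every weighted input has an $\eta$-coreset of size $s$, then a randomized one-pass algorithm stores $s\cdot\polylog(s/\eta)$ input points and outputs a coreset with error $\eta\cdot\polylog(s/\eta)$. Nothing else is assumed: not a bound on sensitivities, dimension, weights, or aspect ratio, and nothing about how the offline coresets are built. The summary is fully mergeable. In particular, for $(k,z)$-clustering in Euclidean spaces and doubling metrics, the optimal offline number of points suffices, up to factors polylogarithmic in that number, on streams of unbounded length and aspect ratio. The general algorithm is not time-efficient. When the offline coreset comes from importance sampling, we give an efficient version.
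\end{abstract}

\section{Introduction}

Many objectives in data analysis are sums of nonnegative terms, one for each data point. In $(k,z)$-clustering, a set $C$ of $k$ centers charges $\dist(x,C)^z$ to the point $x$. In regression, a vector $y$ charges $|\langle x,y\rangle|^p$ to the row $x$. Low-rank approximation, kernel density estimation, and range counting have the same form.

Formally, such a problem is a family $\calF$ of \emph{queries} $f:\calX\to[0,\infty)$ on an arbitrary domain $\calX$. A \emph{weighted set} $w$ is a finite list of \emph{items}, each located at a point of $\calX$ and carrying a positive weight $w(x)$. Its cost under $f$ is $f(w)=\sum_x w(x)f(x)$. An \emph{$\eps$-coreset} of $w$ is a subset of its items with new weights $u$ such that
\[|f(u)-f(w)|\le\eps f(w)\qquad\text{for every }f\in\calF.\]
For many problems, every input has an $\eps$-coreset whose size $s(\eps)$ does not depend on the number $n$ of items.

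\paragraph{Coresets in the streaming model.}
Suppose now that the items arrive one at a time and only a few can be kept. The general tool for this setting is merge-and-reduce~\cite{BS80,HM04}. It applies to every $\calF$ and stores about $s(\eps/\log n)\cdot\log n$ items, so a typical bound $s(\eps)\propto\eps^{-2}$ loses a factor $\log^3 n$.

Cohen-Addad, Woodruff, and Zhou~\cite{CWZ23} asked whether this loss is necessary for Euclidean $(k,z)$-clustering. For points in the grid $[\Delta]^d$, they reduced it to $\poly(\log\log(n\Delta))$ by shortening the stream with online sensitivity sampling before running merge-and-reduce. Later work~\cite{CWWZ25,WWXZ26} absorbs the remaining factor into the word size by storing points in rounded form. This has been done for Euclidean clustering and subspace embeddings, and partly for projection-cost preservation. Each problem needs its own bound on online sensitivities and its own rounding scheme, and the number of stored points still grows with $n$ and with the precision of the input. These results leave open whether the agreement between streaming and offline size is a feature of a few structured problems or a general law.
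\begin{quote}
\emph{Does every problem with small offline coresets have streaming coresets of essentially the same size, regardless of the length of the stream?}
\end{quote}

\subsection{Our Contributions}

We show that the answer is yes. Throughout the paper, $s\ge1$ is an integer, $\eta,\delta\in(0,1)$, and
\begin{equation}\label{eq:L}
L=\left\lceil\log_2\frac{s}{\eta\delta}\right\rceil+20,\qquad N=2^L.
\end{equation}

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $\calF$ be any family of nonnegative functions for which every weighted set has an $\eta$-coreset with at most $s$ items, where $\eta\le cL^{-6}$. Then there is a one-pass, fully mergeable algorithm that stores $O(sL^8)$ weighted items and, on every weighted input of any length, outputs an $O(\eta L)$-coreset with probability at least $1-\delta$.
\end{theorem}

The state of the algorithm is the current coreset and nothing else. Each stored weight is the input weight times a power of two. \emph{Fully mergeable}~\cite{ACHPWY13} means that the same guarantee holds if the input is split among many summaries that are then merged in any order. For coreset bounds of the usual shape, the theorem reads as follows.

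\begin{corollary}\label{cor:poly}
Let $r$ be a constant and $D\ge2$. Suppose that $s(\eps)\le D\eps^{-r}\log^r(D/\eps)$ for all $\eps\in(0,1/2)$. Then there is a one-pass, fully mergeable algorithm that stores $D\eps^{-r}\cdot\polylog\frac{D}{\eps\delta}$ items and outputs an $\eps$-coreset with probability at least $1-\delta$.
\end{corollary}

A streaming coreset is also an offline coreset. Hence, whenever the offline bound is tight, Corollary~\ref{cor:poly} is optimal up to the polylogarithmic factor. Figure~\ref{fig:summary} compares the known transformations.

\begin{figure}[htb]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|}\hline
Method & Applies to & Overhead in stored points\\\hline\hline
Merge-and-reduce~\cite{BS80,HM04} & every family & $\polylog n$\\\hline
Online sampling first~\cite{CWZ23} & small online sensitivity & $\poly(\log\log(n\Delta))$\\\hline
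With rounding~\cite{CWWZ25,WWXZ26} & specific problems & as above, fewer bits per point\\\hline\hline
Theorem~\ref{thm:main} & every family & independent of $n$ and $\Delta$\\\hline
\end{tabular}
\caption{Offline-to-streaming transformations for constant $\delta$. Factors $\polylog(s/\eps)$ are omitted.}
\label{fig:summary}
\end{figure}

The proof uses less than the existence of coresets. It is enough that the subsets of any fixed weighted set $v$ have $s$-bit descriptions that determine each cost to within $\eta f(v)$; see Definition~\ref{def:comp}. Thus an arbitrary offline data structure also yields a streaming coreset.

\paragraph{Clustering and other applications.}
Known offline bounds can now be imported without any further analysis. We write $\tO(g)$ for $g\cdot\polylog(g)$.

\begin{corollary}\label{cor:apps}
Fix $z,p\ge1$ and $\delta\in(0,1)$. For each problem below there is a one-pass, fully mergeable $\eps$-coreset that stores the stated number of input points, on inputs of any length and aspect ratio. The citations are to the offline bounds.
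\begin{enumerate}
\item Euclidean $(k,z)$-clustering in any dimension: $\tO\big(\min\{k^{(2z+2)/(z+2)}\eps^{-2},\,k\eps^{-z-2}\}\big)$ \cite{CLSS22,HLW24}.
\item $(k,z)$-clustering in doubling dimension $D$: $\tO(kD\eps^{-2})$ for $z\le2$, and $\tO\big(kD\min\{k^{1-2/z}\eps^{-2},\eps^{-z}\}\big)$ for $z>2$ \cite{CSS21,HHLX26}.
\item $k$-median in planar graphs: $\tO(k\eps^{-2})$ \cite{CDRSS25}.
\item $\ell_p$ subspace embeddings in $\R^d$: $\tO(d^{\max\{1,p/2\}}\eps^{-2})$ \cite[Chapter 15]{LT91}.
\item Rank-$k$ projection-cost preservation: $\tO(k\eps^{-2})$ \cite{CEMMP15}.
\item Gaussian kernel densities in $\R^d$, with additive error $\eps$ at all queries simultaneously: $\tO(\sqrt d/\eps)$ \cite{PT20}.
\end{enumerate}
\end{corollary}

The first bound is tight up to logarithmic factors even offline, and so is the second outside of very low dimension~\cite{CLSS22,HHLX26}. Items 1 and 4 match the word counts of~\cite{CWWZ25,WWXZ26} while keeping exact input points. Item 5 removes the additive term $k^2\eps^{-2}\polylog(1/\eps,\log(nd\kappa))$ from the word count of~\cite{WWXZ26}, where $\kappa$ is a condition number.

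Like~\cite{CWZ23}, we can also ask for correctness at all times. For clustering in $[\Delta]^d$ this costs a factor $\poly(\log\log(nd\Delta))$, which recovers their insertion-only theorem; see Corollary~\ref{cor:alltimes}.

\paragraph{An efficient version.}
We say that $\calF$ admits \emph{$(s,\eta)$-sampling} if every weighted set $v$ has probabilities $q(x)\in(0,1]$, with $\sum_xq(x)\le s$, such that the following holds. If each item is kept independently with probability $q(x)$ and given weight $v(x)/q(x)$, then the sample $u$ satisfies $\E\sup_f|f(u)-f(v)|/f(v)\le\eta$. The probabilities may depend on $v$ in any way. In particular, they need not decrease as items are added.

\begin{theorem}\label{thm:efficient}
There is an absolute constant $c>0$ such that if $\calF$ admits $(s,\eta)$-sampling and $\eta\le cL^{-3/2}$, then a one-pass, fully mergeable algorithm stores $O(sL)$ items and outputs an $O(\eta L^{3/2})$-coreset with probability at least $1-\delta$. It accesses $\calF$ only through an oracle for the probabilities $q$ on sets of $4s$ items, and it uses $\poly(s,L)$ expected operations and oracle calls per insertion or merge.
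\end{theorem}

\paragraph{Scope of the results.}
Theorem~\ref{thm:main} and its corollaries bound the size of the summary. They do not bound the time or scratch space needed to compute an update. The logarithmic factors are surely not optimal, and we gain nothing when $s$ is already polynomial in $n$, as in graph sparsification. We do not handle deletions.

The input items must be fixed before the algorithm draws its coins, although their order and the merge schedule may be adaptive. Randomness is necessary. For quantiles our algorithm is comparison-based, and deterministic comparison-based summaries need $\Omega(\eps^{-1}\log(\eps n))$ items~\cite{CV20}.

\subsection{Technical Overview: Initial Challenges}

\paragraph{Online sampling may keep everything.}
The method of~\cite{CWZ23} needs the online sensitivities to have a small sum, and small coresets do not imply this. For $1$-median on the points $2,4,8,\ldots$ of the line, each new point accounts for half of the cost so far of the center $0$, so online sampling discards nothing. One can also discard old samples as their importance falls~\cite{BFLR19,KPPS17}. But this ties the space to a particular sampling bound, which can be polynomially larger than the best coreset.

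\paragraph{There is no global time scale.}
For additive error, the KLL quantile sketch~\cite{KLL16} and its generalization by Karnin and Liberty~\cite{KL19} can replace the bottom of the merge tree by uniform sampling, because all items lose importance at the same rate. Relative error is different. Imagine one cluster that receives a point at every step and another that almost never does. The stored points of the slow cluster stay important. If they take part in every compression, their errors accumulate without bound. There can be $s$ such time scales, and for a general $\calF$ we have no clusters with which to separate them.

Relative-error quantiles already show this difficulty. They required the exponential compaction schedule of~\cite{CKLTV23} and further ideas specific to that problem~\cite{GSWY25,DV26}.

\subsection{Technical Overview: Algorithmic Intuition}

As in the quantile sketches above, our algorithm keeps a buffer and \emph{compacts} it when it is full. A compaction chooses a block of items and, in an unbiased way, deletes some of them and doubles others. The weights of all $n$ items therefore form a martingale, a viewpoint we take from~\cite{KPPS17}. In the analysis, the \emph{importance} of an item is the largest fraction of the \emph{final} cost of a query that it currently carries. The algorithm never needs to know this number.

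\paragraph{Fair compaction.}
Each item of the block is exposed to relative error $\eta$. Our main idea is to choose the block at random so that \emph{every item, conditioned on being exposed, is deleted with constant probability}. Only $\poly(N)$ items ever become important, so each of them is exposed only $O(\log N)=O(L)$ times while it is important. This replaces the depth $\log n$ of the merge tree. It plays the role of the random schedule in~\cite{CKLTV23}, with no order on the items to guide it.

We find such a distribution by duality. Given arbitrary prices on the items, we need a block whose deleted items have a constant fraction of its total price. A class of items of nearly equal price would do, but each class may be too small to compress. We therefore rescale the classes by very different factors and compress them together. Some class is compressed well, and we keep the result for that class only.

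The other classes now enter the error bound. The more expensive ones were scaled down and are harmless. The cheaper ones were scaled up, but their low price lets us demand that an item is scaled up far less often than it is deleted. With high probability, a scaled-up item never matters.

\paragraph{Small steps.}
Almost all compactions involve only unimportant items. Their number is unbounded and $\calF$ may be infinite, so a union bound is not available. Instead we track the probability that an imaginary independent sample of the current weights would fail to be a coreset. This probability is a smooth function of the weights, and small martingale steps barely change its expectation.

\paragraph{Large steps.}
Bounding the exposures of each item does not yet bound the error. A query chosen after the fact might see its cost handed from old items to fresh ones again and again. We exclude this by requiring each compaction to be roughly balanced on every subset fixed in advance. Independent signs have this property, but they can be far less accurate than the best coreset. We obtain both properties by subtracting two uniformly random subsets that have the same coreset, a form of Beck's partial coloring argument~\cite{Bec81}.

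\subsection{Preliminaries}

We identify a weighted set with its weight vector, extend $f(u)=\sum_xu(x)f(x)$ to real vectors, and multiply vectors coordinatewise. Several items may share a location. For a weighted set $v$ and a real vector $y$ on its items, define the seminorm
\[\|y\|_v=\sup_{f\in\calF,\ f(v)>0}\frac{|f(yv)|}{f(v)},\]
where an empty supremum is $0$. Thus $|f(yv)|\le\|y\|_vf(v)$ for every $f\in\calF$. The \emph{sensitivity}~\cite{LS10} of an item $x$ in $v$ is $\sup_fv(x)f(x)/f(v)$.

\begin{definition}[Compressible family]\label{def:comp}
The family $\calF$ is \emph{$(s,\eta)$-compressible} if, for every weighted set $v$ with $m\ge1$ items, there is a map $\varphi$ on $\{0,1\}^m$ with at most $(4ms/\eta)^s$ values such that $\varphi(y)=\varphi(y')$ implies $\|y-y'\|_v\le3\eta$. We call $\varphi(y)$ the \emph{fingerprint} of $y$.
\end{definition}

We assume throughout that $\eta\le2^{-14}/L$. By~\eqref{eq:L},
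\begin{equation}\label{eq:N}
sL\le s/\eta\le2^{-20}N\qquad\text{and}\qquad 1/N\le2^{-20}\min\{\eta,\delta\}.
\end{equation}

We use Hoeffding's inequality, and its consequence that a Hamming ball of radius $h/4$ covers at most an $e^{-h/8}$ fraction of $\{0,1\}^h$. We use the maximal inequality $\Pr[\sup_tY_t\ge r]\le Y_0/r$ for nonnegative martingales. We also need three standard results.

\begin{fact}[Sauer--Shelah lemma]\label{fact:sauer}
If a family of subsets of $A$ has more than $2^{|A|-1}$ members, then there is $A'\subseteq A$ with $|A'|\ge|A|/2$ such that every subset of $A'$ is the intersection of $A'$ with a member of the family.
\end{fact}

Let $\calG\subseteq[0,1]^H$. A set $A\subseteq H$ is \emph{$t$-shattered} by $\calG$ if there is $h\in\R^A$ such that, for every $B\subseteq A$, some $g\in\calG$ has $g\ge h+t$ on $B$ and $g\le h-t$ on $A\setminus B$.

\begin{theorem}[{\cite[Lemma 3.5]{ABCH97}}]\label{thm:abch}
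There are absolute constants $c_0,C_0>0$ such that the following holds for $t\in(0,1)$ and $d\ge1$. If no set of more than $d$ elements is $c_0t$-shattered by $\calG\subseteq[0,1]^H$, then $\calG$ contains a $t$-net of itself in the $\ell_\infty$ norm of size at most $\exp(C_0d\log^2(2|H|/t))$.
\end{theorem}

\begin{theorem}[{Contraction principle and Kahane's inequality, \cite[Chapter 4]{LT91}}]\label{thm:kahane}
Let $\xi$ be a vector of independent uniform signs and let $\|\cdot\|$ be a seminorm. For every vector $\psi$ with entries in $[0,1]$ and every $p\ge1$, we have $(\E\|\psi\xi\|^p)^{1/p}\le C\sqrt p\,\E\|\xi\|$, where $C$ is an absolute constant.
\end{theorem}

\section{Sampling Properties of Compressible Families}\label{sec:sampling}

The sensitivity framework~\cite{LS10,FL11} builds coresets from a bound on total sensitivity and a uniform convergence bound. In this section we go in the opposite direction, and then extend uniform convergence from independent samples to martingales. Polynomial losses are harmless here, because they end up inside a logarithm.

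\subsection{Fingerprints and Total Sensitivity}

We first observe that a rounded coreset serves as a fingerprint.

\begin{lemma}\label{lem:fingerprint}
If every weighted set has an $\eta$-coreset with at most $s$ items, then $\calF$ is $(s,\eta)$-compressible.
\end{lemma}
\begin{proof}
Fix $v$ and let $\sigma(x)=\sup_{f(v)>0}f(x)/f(v)$. For each $y\in\{0,1\}^m$, choose an $\eta$-coreset $u$ of $yv$ with at most $s$ items. Since $u(x)f(x)\le f(u)\le2f(v)$ for all $f$, we have $u(x)\sigma(x)\le2$. Let $\varphi(y)$ list the items of $u$ together with the integers $\lfloor u(x)\sigma(x)s/\eta\rfloor$. There are at most $(1+m(2s/\eta+1))^s\le(4ms/\eta)^s$ such lists.

If $\varphi(y)=\varphi(y')$, then the two coresets satisfy $|f(u)-f(u')|\le s\cdot(\eta/s)f(v)$. Each of them approximates its own set to within $\eta f(v)$. Hence $\|y-y'\|_v\le3\eta$.
\end{proof}

Next we show that a large total sensitivity would produce a set that cannot be compressed.

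\begin{lemma}\label{lem:sens}
If $\calF$ is $(s,\eta)$-compressible, then the sum $T$ of the sensitivities in any weighted set $v$ satisfies $T\le128sL\le2^{-13}N$.
\end{lemma}
\begin{proof}
Assume $T>0$. For each item $x$ of positive sensitivity, choose a query $f_x$, rescaled so that $f_x(v)=1$, for which $r_x=v(x)f_x(x)$ is at least half the sensitivity of $x$. Keep each such $x$ independently with probability $r_x/8$ and give it weight $8v(x)/r_x$. A kept item $x$ contributes exactly $8$ to $f_x$. Call it \emph{isolated} if the other kept items contribute at most $2$ to $f_x$.

By Markov's inequality, $x$ is kept and isolated with probability at least $r_x/16$. So in some outcome the isolated items form a weighted set $v'$ with $h\ge T/32$ items. If $y,y'\in\{0,1\}^h$ differ at $x$, then $f_x$ shows that $\|y-y'\|_{v'}\ge6/10>3\eta$. All fingerprints for $v'$ are therefore distinct, which gives $2^h\le(4hs/\eta)^s$.

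With $b=h/s$, this says $2^b\le4bs^2/\eta$. Since $b\le2\cdot2^{b/2}$, we get $b\le2\log_2(8s^2/\eta)\le4L$. Thus $T\le32h\le128sL$, and the last inequality of the lemma follows from~\eqref{eq:N}.
\end{proof}

\subsection{Martingales with Small Steps}\label{sec:small}

Let $\calF$ be $(s,\eta)$-compressible and fix a weighted set $w_0$. Queries with $f(w_0)=0$ vanish on all of its items, so we discard them. We rescale the others so that $f(w_0)=1$, and write
\[\sigma(x)=\sup_ff(x),\qquad \|u\|_\calF=\sup_f|f(u)|,\qquad T=\sum_x\sigma(x)w_0(x)\le2^{-13}N.\]
Items with $\sigma(x)=0$ affect no query and are ignored in this subsection.

Let $\lambda=N^3$. For a vector $u\ge0$, its \emph{Poisson sample} is $\hat u(x)=P_x/(\lambda\sigma(x))$, where the $P_x$ are independent Poisson variables with means $\lambda\sigma(x)u(x)$. For every query,
\begin{equation}\label{eq:var}
\E f(\hat u)=f(u),\qquad \operatorname{Var}f(\hat u)=\sum_x\frac{u(x)f(x)^2}{\lambda\sigma(x)}\le\frac{f(u)}{\lambda}.
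\end{equation}
Our potential function is
\[\Phi(u)=\Pr\big[\|\hat u-w_0\|_\calF>20\eta\big].\]
We bound its initial value by the classical double-sample argument, with fingerprints in place of a VC dimension.

\begin{lemma}\label{lem:poisson}
$\Phi(w_0)\le4N^{-2}$.
\end{lemma}
\begin{proof}
Let $b,b'$ be independent Poisson samples of $w_0$ and let $v=b+b'$. Let $\mathcal B$ be the event that some query satisfies
\begin{equation}\label{eq:bad}
f(v)\ge1/2\qquad\text{and}\qquad|f(b)-f(v)/2|>4\eta f(v).
\end{equation}
Suppose that $|f(b)-1|>20\eta$ for some $f$. By~\eqref{eq:var} and Chebyshev's inequality, $|f(b')-1|\le\eta$ with probability at least $1/2$. In that case $d=|f(b)-f(b')|$ exceeds $19\eta$, and $1/2\le f(v)\le2+2\eta+d$. It follows that $d>8\eta f(v)$, which is~\eqref{eq:bad}. Hence $\Phi(w_0)\le2\Pr[\mathcal B]$.

Regard $v$ as a weighted set with one item for each Poisson draw. The expected number of items is $2\lambda T\le N^4$, so there are at most $N^6$ of them except with probability $N^{-2}$. Condition on such a $v$. Then $b$ is distributed as $yv$ for a uniform $0/1$ vector $y$, and there are at most $N^{7s}$ fingerprints.

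Consider a fingerprint for which some $y$ and some $f$ satisfy~\eqref{eq:bad}. Every $y'$ with this fingerprint has $|f(y'v)-f(v)/2|>\eta f(v)$, for the same $f$. Each item contributes at most $1/\lambda$ to $f(v)$, so the squared contributions sum to at most $f(v)/\lambda$. By Hoeffding's inequality, this fingerprint has probability at most
\[2\exp(-2\eta^2\lambda f(v))\le2\exp(-\eta^2N^3)\le2e^{-sN}.\]
Therefore $\Pr[\mathcal B]\le N^{-2}+2N^{7s}e^{-sN}\le2N^{-2}$.
\end{proof}

We now pass from independent samples to martingales. The coordinates of a step may be correlated in any way.

\begin{lemma}\label{lem:martingale}
Let $(u_t)_{t\ge0}$ be a martingale of nonnegative vectors with $u_0=w_0$ and
\[\E\sum_{t\ge1}\|\sigma\cdot(u_t-u_{t-1})\|_1^2\le N^{-8}.\]
Then $\Pr[\sup_t\|u_t-w_0\|_\calF>40\eta]\le10N^{-2}$.
\end{lemma}
\begin{proof}
We can write $\Phi(u)=\E\Psi(P)$, where $\Psi$ is a fixed $\{0,1\}$-valued function of the Poisson counts. Such an expectation is a smooth function of the means, and its derivative with respect to the mean of $P_x$ is $\E[\Psi(P+\one_x)-\Psi(P)]$. Hence $\nabla\Phi$ is bounded, and $|\partial_x\partial_{x'}\Phi|\le2\lambda^2\sigma(x)\sigma(x')$ on the nonnegative orthant. By Taylor's theorem,
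\[\Phi(u_t)\le\Phi(u_{t-1})+\langle\nabla\Phi(u_{t-1}),u_t-u_{t-1}\rangle+\lambda^2\|\sigma\cdot(u_t-u_{t-1})\|_1^2.\]
Let $\tau$ be the first time at which $\|u_t-w_0\|_\calF>40\eta$. The linear terms have mean zero. So by Lemma~\ref{lem:poisson}, for every $t$,
\[\E\Phi(u_{\min\{t,\tau\}})\le4N^{-2}+N^6\cdot N^{-8}=5N^{-2}.\]

Suppose that $r=|f(u)-1|>40\eta$ for some query. By~\eqref{eq:var}, the probability that $|f(\hat u)-f(u)|\ge r/2$ is at most $4(1+r)/(\lambda r^2)\le1/2$, and so $\Phi(u)\ge1/2$. It follows that $\Pr[\tau\le t]\le10N^{-2}$ for every $t$.
\end{proof}

\section{Halving Schemes}\label{sec:halving}

In this section we construct the offline primitive used by the streaming algorithm. A vector $\chi\in\{-1,0,1\}^m$ describes which items are deleted, left alone, and doubled.

\begin{definition}[Halving scheme]\label{def:halving}
An \emph{$(m,\eta',\beta)$-halving scheme} assigns to each weighted set $v$ with exactly $m$ items a distribution $\calD_v$ on $\{-1,0,1\}^m$ such that, for $\chi\sim\calD_v$:
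\begin{enumerate}
\item[(H1)] $\chi$ and $-\chi$ have the same distribution;
\item[(H2)] $\E\|\chi\|_1\ge m/16$;
\item[(H3)] $\Pr[\|\chi\|_v>\eta']\le N^{-15}$;
\item[(H4)] $\Pr[\|\psi\chi\|_v>\beta]\le N^{-15}$ for every fixed $\psi\in[0,1]^m$.
\end{enumerate}
\end{definition}

These conditions do not change when $v$ is multiplied by a positive scalar, so we take $\calD_v$ to be invariant under such scaling. The parameter $\eta'$ will govern the final error, while $\beta$ only has to be a small multiple of $1/L$.

\subsection{Halving from Arbitrary Coresets}

Let $c_1>0$ be a sufficiently small absolute constant and set
\[\alpha=c_1L^{-6},\qquad m=\lceil2^{14}sL/\alpha\rceil.\]
In this subsection $\calF$ is $(s,\eta)$-compressible and $\eta\le cL^{-6}$, where $c$ is small enough in terms of $c_1$ that $\eta<\alpha/48$ and $m\le s/\eta^2\le N^2$. Fix a weighted set $v$ with $m$ items. It has at most $N^{3s}\le e^{3sL}$ fingerprints.

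Our first goal is to find half of the items on which independent signs are roughly balanced. The obstacles are shattered sets, as in~\cite{MV03}. For $0/1$-valued queries, a related use of incompressible subsets appears in~\cite{BG25}. Define
\[\calG=\{0\}\cup\big\{(v(x)f(x)/f(v))_x : f\in\calF,\ f(v)>0\big\}.\]
Every $g\in\calG$ is nonnegative with $\|g\|_1\le1$, and $\|y\|_v=\sup_{g\in\calG}|\langle g,y\rangle|$. Call a nonempty set $A$ of items an \emph{obstruction} if it is $(\alpha/|A|)$-shattered by $\calG$.

\begin{lemma}\label{lem:obstruction}
There is a set $H$ of at least $m/2$ items that contains no obstruction.
\end{lemma}
\begin{proof}
Let $A_1,\ldots,A_r$ be a maximal family of disjoint obstructions and let $H$ consist of the remaining items. It suffices to show that $\sum_i|A_i|\le m/2$. For each $i$ and each $B\subseteq A_i$, fix a vector $g_{i,B}\in\calG$ as in the definition of shattering.

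Select each $A_i$ independently with probability $\alpha/64$. Say that $B\subseteq A_i$ is \emph{clean} if $g_{i,B}$ has total mass at most $\alpha/16$ on the selected sets other than $A_i$. By Markov's inequality, each $B$ fails to be clean with probability at most $1/4$. So with probability at least $1/2$, more than half of the subsets of $A_i$ are clean. This event is independent of whether $A_i$ is selected. Call $i$ \emph{good} if both events occur, and fix an outcome with
\[\sum_{i\text{ good}}|A_i|\ge\frac{\alpha}{128}\sum_i|A_i|.\]
For good $i$, apply Fact~\ref{fact:sauer} to the clean subsets to obtain $A_i'\subseteq A_i$. Let $U$ be the union of these sets, so that $|U|\ge\frac{\alpha}{256}\sum_i|A_i|$.

Let $y,y'$ be $0/1$ vectors supported on $U$ that differ on more than a quarter of some $A_i'$. Choose clean sets $B^+,B^-\subseteq A_i$ whose intersections with $A_i'$ are $\{x\in A_i':y(x)>y'(x)\}$ and $\{x\in A_i':y(x)<y'(x)\}$, respectively. Each position of $A_i'$ where the vectors differ contributes at least $2\alpha/|A_i|$ to the following inner product, and cleanliness controls the rest of $U$:
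\[\langle g_{i,B^+}-g_{i,B^-},\,y-y'\rangle\ge\frac{2\alpha}{|A_i|}\cdot\frac{|A_i|}{8}-2\cdot\frac{\alpha}{16}=\frac{\alpha}{8}.\]
Thus $\|y-y'\|_v\ge\alpha/16>3\eta$, and $y,y'$ have different fingerprints.

Consequently, the vectors in $\{0,1\}^U$ with a given fingerprint lie in a Hamming ball of radius $|U|/4$. Hence $e^{|U|/8}\le e^{3sL}$, and $\sum_i|A_i|\le256\cdot24sL/\alpha\le m/2$.
\end{proof}

On the set $H$, a chaining argument controls independent signs.

\begin{lemma}\label{lem:chaining}
Let $\xi$ consist of independent uniform signs on $H$ and zeros elsewhere. For every $\psi\in[0,1]^m$, we have $\|\psi\xi\|_v\le2^{-14}/L$ with probability at least $1-N^{-15}/2$.
\end{lemma}
\begin{proof}
Restrict $\calG$ to $H$. Since $H$ contains no obstruction, every $t$-shattered subset of $H$ has fewer than $\alpha/t$ elements. Also, every entry of every $g\in\calG$ is below $2\alpha$, as otherwise $g$ and $0$ would $\alpha$-shatter a single item.

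Let $I=\lceil\log_2m\rceil\le2L$ and $t_i=2\alpha2^{-i}$ for $0\le i\le I$. The set $\calG_0=\{0\}$ is a $t_0$-net. For $i\ge1$ we have $\log(2m/t_i)=O(L)$, so Theorem~\ref{thm:abch} gives a $t_i$-net $\calG_i\subseteq\calG$ of size $\exp(O(2^iL^2))$. The implied constants do not depend on $c_1$, because $\alpha\ge1/N$ and $m\le N^2$.

For $g\in\calG$, let $g_i$ be a nearest point of $\calG_i$. The difference $g_i-g_{i-1}$ takes $\exp(O(2^iL^2))$ values as $g$ varies, and
\[\|g_i-g_{i-1}\|_2^2\le\|g_i-g_{i-1}\|_\infty\|g_i-g_{i-1}\|_1\le6t_i=12\alpha2^{-i}.\]
By Hoeffding's inequality, each value satisfies
\[\Pr\big[|\langle\psi\xi,g_i-g_{i-1}\rangle|>C\sqrt\alpha L\big]\le2\exp(-C^22^iL^2/24).\]
For a large absolute constant $C$, a union bound shows that none of these events occurs, except with probability $N^{-15}/2$. Then every $g\in\calG$ has
\[|\langle\psi\xi,g\rangle|\le I\cdot C\sqrt\alpha L+mt_I\le2C\sqrt\alpha L^2+2\alpha.\]
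This is at most $2^{-14}/L$ when $c_1$ is small enough.
\end{proof}

We now combine the rough balance of independent signs with the accuracy of fingerprints.

\begin{lemma}\label{lem:halving}
If $\calF$ is $(s,\eta)$-compressible and $\eta\le cL^{-6}$, then it has an $(m,3\eta,2^{-14}/L)$-halving scheme with $m=O(sL^7)$ and $m\le N^2$.
\end{lemma}
\begin{proof}
Draw $y$ uniformly from $\{0,1\}^H$. Then draw $y'$ uniformly from the vectors in $\{0,1\}^H$ with the same fingerprint as $y$, and output $\chi=y-y'$. All vectors are extended by zero outside $H$.

The pairs $(y,y')$ and $(y',y)$ have the same distribution. This gives (H1) and shows that $y'$ is also uniform. Property (H3) holds with probability one. We can write $\chi=(\xi-\xi')/2$, where each of $\xi,\xi'$ is a uniform sign vector on $H$, so (H4) follows from Lemma~\ref{lem:chaining} and the triangle inequality.

For (H2), let $Y\subseteq\{0,1\}^H$ be the class of one fingerprint. It is chosen with probability $|Y|2^{-|H|}$. Given $y\in Y$, the probability that $\|y-y'\|_1\le|H|/4$ is at most $2^{|H|}e^{-|H|/8}/|Y|$. Summing over the classes,
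\[\Pr\big[\|\chi\|_1\le|H|/4\big]\le e^{3sL}e^{-|H|/8}\le1/2.\]
Hence $\E\|\chi\|_1\ge|H|/8\ge m/16$.
\end{proof}

\subsection{Halving from Importance Sampling}

When the offline coreset is a sample, independent signs suffice.

\begin{lemma}\label{lem:halving:sampling}
If $\calF$ admits $(s,\eta)$-sampling, then it is $(3s,3\eta)$-compressible and has a $(4s,\eta',\eta')$-halving scheme with $3\eta\le\eta'=O(\eta\sqrt L)$. The scheme puts independent uniform signs on $H=\{x:q(x)\le1/2\}$ and zeros elsewhere.
\end{lemma}
\begin{proof}
By Markov's inequality, some sample has at most $3s$ items and error at most $3\eta$. So Lemma~\ref{lem:fingerprint} gives compressibility.

Let $v$ have $m=4s$ items. At most $2s$ of them lie outside $H$, which gives (H2), and (H1) is clear. Let $Z(x)$ be $1/q(x)$ if $x$ is sampled and $0$ otherwise. For $x\in H$ we can realize it as $Z(x)=(1+\chi(x))B_x/(2q(x))$, where the $B_x$ are independent Bernoulli variables with means $2q(x)$. Then $\E[Z-\one\mid\chi]=\chi$, and Jensen's inequality gives $\E\|\chi\|_v\le\E\|Z-\one\|_v\le\eta$.

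By Theorem~\ref{thm:kahane} with $p=15L$ and Markov's inequality, $\Pr[\|\psi\chi\|_v>2C\sqrt p\,\eta]\le2^{-p}=N^{-15}$ for every $\psi\in[0,1]^m$. This gives (H3) and (H4).
\end{proof}

\section{The Streaming Algorithm}\label{sec:algorithm}

In this section $\calF$ is $(s,\eta)$-compressible and has an $(m,\eta',\beta)$-halving scheme with
\begin{equation}\label{eq:assume}
m\le N^3,\qquad \eta\le\eta'\le2^{-14}/L,\qquad \beta\le2^{-14}/L.
\end{equation}
We set $\rho=N^{20}$, $K=63L$, and $M=Km$.

\subsection{Fair Compaction}

Let $w$ be a weighted set with $M$ items. A \emph{move} is a vector $a$ on these items with exactly $m$ nonzero entries, each of the form $\rho^i$ for an integer $|i|\le m$, such that the \emph{block} $G=\{x:a(x)=1\}$ is nonempty. There are finitely many moves.

To \emph{execute} a move, we draw $\chi\sim\calD_{aw}$ and replace $w(x)$ by $(1+\chi(x))w(x)$ for each $x\in G$. Items outside $G$ keep their weights. Let $\kappa_a(x)$ be the probability that this deletes $x$. By (H1), $\kappa_a(x)=\frac12\E|\chi(x)|$ for $x\in G$, and $\kappa_a(x)=0$ otherwise.

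The next lemma is the heart of the algorithm. It says that each item is deleted almost as often as it lies in the block, and far more often than it is scaled up.

\begin{lemma}\label{lem:fair}
There is a distribution $\pi_w$ on moves such that, for every item $x$,
\[\E_{a\sim\pi_w}\big[a(x)^3\,\one\{a(x)\ge1\}\big]\le128\,\E_{a\sim\pi_w}[\kappa_a(x)].\]
\end{lemma}
\begin{proof}
Let $d_a(x)=a(x)^3\one\{a(x)\ge1\}-128\kappa_a(x)$. By the minimax theorem, it suffices to find, for each vector of prices $p\ge0$, a move with $\langle p,d_a\rangle\le0$. By continuity we may assume that $p>0$.

Define the level of $x$ to be $\lfloor\log_2p(x)\rfloor$. Since $M=Km$, we can choose $m$ items whose levels are all congruent modulo $K$. Group them by level into nonempty classes $G_1,\ldots,G_r$, in increasing order of price. Let $v$ be the weighted set that equals $\rho^{-i}w$ on $G_i$, and let $\chi\sim\calD_v$. By (H2), some class $G_j$ satisfies $\sum_{x\in G_j}\E|\chi(x)|\ge|G_j|/16$.

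Let $a=\rho^{j-i}$ on $G_i$ for each $i$, and $a=0$ elsewhere. This is a move with block $G_j$. Since $aw=\rho^jv$, we have $\calD_{aw}=\calD_v$. The prices on $G_j$ lie in $[P,2P)$ for a power of two $P$, and so
\[128\langle p,\kappa_a\rangle\ge128\cdot P\cdot|G_j|/32=4P|G_j|.\]
For $i<j$, the prices on $G_i$ are below $2P\cdot2^{-K(j-i)}$. As $\rho^32^{-K}=N^{-3}\le1/m$,
\[\sum_xp(x)a(x)^3\one\{a(x)\ge1\}\le2P|G_j|+2P\sum_{i<j}|G_i|\,(\rho^32^{-K})^{j-i}\le2P|G_j|+2P\le4P|G_j|.\]
Hence $\langle p,d_a\rangle\le0$.
\end{proof}

Algorithm~\ref{alg:main} executes random moves until the buffer is small again. Since blocks are nonempty, Lemma~\ref{lem:fair} shows that an iteration deletes at least $1/128$ items in expectation. It never deletes more than $m$, so it deletes some item with probability at least $1/(128m)$. In particular, the loop terminates almost surely. A buffer holds fewer than $M$ items between operations and fewer than $2M$ during a merge.

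\begin{algorithm}[htb]
\caption{Inserting an item or merging two summaries}\label{alg:main}
\begin{algorithmic}[1]
\Require A buffer, together with a new weighted item or a second buffer
\Ensure A buffer with fewer than $M$ items
\State Add the new item, or all items of the second buffer, to the buffer
\While{the buffer has at least $M$ items}
\State Let $w$ consist of any $M$ of its items, with their current weights
\State Draw a move $a\sim\pi_w$ \Comment{Lemma~\ref{lem:fair}}
\State Draw $\chi\sim\calD_{aw}$ \Comment{Definition~\ref{def:halving}}
\State For each $x$ with $a(x)=1$, multiply its weight by $1+\chi(x)$
\State Discard the items of weight zero
\EndWhile
\end{algorithmic}
\end{algorithm}

\subsection{Error Analysis}

Let $w_0$ be the entire input. We normalize the queries and define $\sigma$, $\|\cdot\|_\calF$, and $T$ as in Section~\ref{sec:small}. Number the iterations of the loop, over all buffers, as \emph{rounds} $t=1,2,\ldots$. Let $w_t$ be the vector of all weights after round $t$. Deleted items have weight zero, and items that have not yet arrived have their input weight. After the last round, $w_t$ stays constant and we set $a_t=0$.

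Let $a_t$, $G_t$, and $\chi_t$ be the move, block, and sign vector of round $t$, extended by zero to all items. Put
\[v_t=a_tw_{t-1},\qquad e_t=w_t-w_{t-1}=\one_{G_t}\chi_tv_t.\]
Let $\calH_t$ be the history just before $a_t$ is drawn, including the choice of the $M$ items. We call a quantity of round $t$ \emph{predictable} if it is determined by $\calH_t$ and $a_t$. By (H1), $\E[e_t\mid\calH_t,a_t]=0$.

The \emph{importance} of $x$ is $\mu_t(x)=\sigma(x)w_t(x)$. It bounds the contribution $w_t(x)f(x)$ of $x$ to every query. It is a nonnegative martingale that changes only by doubling or by dropping to zero. Its supremum $\mu^*(x)$ therefore satisfies
\begin{equation}\label{eq:max}
\sum_x\Pr[\mu^*(x)\ge r]\le T/r\qquad\text{for all }r>0.
\end{equation}
In round $t$, an item is \emph{tiny} if $\mu_{t-1}(x)<N^{-18}$, \emph{heavy} if $\mu_{t-1}(x)\ge N^{-12}$, and \emph{medium} otherwise. A round is \emph{large} if its block contains a heavy item, and \emph{small} otherwise. Let $V_t$ be the set of items of $G_t$ that are not tiny. All of these notions are predictable. Finally, set $J=2560L$.

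We first collect the consequences of fairness.

\begin{lemma}\label{lem:events}
The expected number of large rounds is at most $N^{13}$. Moreover, with probability at least $1-4/N$, all of the following hold.
\begin{enumerate}
\item[(i)] There are at most $N^{14}$ large rounds.
\item[(ii)] Each item belongs to $V_t$ for at most $J$ rounds $t$.
\item[(iii)] In every round $t$, each item $x\notin V_t$ has $\sigma(x)v_t(x)\le N^{-18}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g\ge0$ be nondecreasing. We apply Lemma~\ref{lem:fair} conditionally on $\calH_t$ and use that each item is deleted at most once:
\begin{equation}\label{eq:charge}
\begin{split}
\E\sum_{t,x}a_t(x)^3\one\{a_t(x)\ge1\}\,g(\mu_{t-1}(x))
&\le128\,\E\sum_{t,x}\one\{x\text{ is deleted in round }t\}\,g(\mu_{t-1}(x))\\
&\le128\sum_x\E g(\mu^*(x)).
\end{split}
\end{equation}
Take $g(r)=\one\{r\ge N^{-12}\}$. By~\eqref{eq:max}, the expected number of large rounds is at most $128TN^{12}\le N^{13}$. So (i) fails with probability at most $1/N$.

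For (ii), condition on $\calH_t$ and on $x\in G_t$. By Lemma~\ref{lem:fair}, round $t$ then deletes $x$ with probability at least $1/128$. So from the moment $x$ is no longer tiny, it survives $J$ blocks with probability at most $(1-1/128)^J\le N^{-20}$. By~\eqref{eq:max}, (ii) fails with probability at most $TN^{18}\cdot N^{-20}\le1/N$.

For (iii), note that $\sigma(x)v_t(x)=a_t(x)\mu_{t-1}(x)$. If $a_t(x)=1$ and $x\notin V_t$, then $x$ is tiny and the bound holds. If $a_t(x)\le1/\rho$, the bound holds unless $\mu^*(x)>N^2$, which happens for some $x$ with probability at most $T/N^2\le1/N$.

It remains to treat $a_t(x)\ge\rho$. Take $g(r)=\min\{1,N^{18}r\}^2$. A violation of (iii) then has $a_t(x)^2g(\mu_{t-1}(x))\ge1$, so it adds at least $\rho$ to the sum on the left of~\eqref{eq:charge}. By~\eqref{eq:max},
\[\sum_x\E g(\mu^*(x))=\int_0^12r\sum_x\Pr[\mu^*(x)\ge rN^{-18}]\,dr\le2TN^{18}.\]
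The expected number of such violations is therefore at most $256TN^{18}/\rho\le1/N$.
\end{proof}

Next we bound the steps taken by items that are not heavy. Let $e_t^{\mathrm{tiny}}$ be the restriction of $e_t$ to the tiny items, so that $e_t=e_t^{\mathrm{tiny}}+\one_{V_t}e_t$.

\begin{lemma}\label{lem:light}
\begin{enumerate}
\item[(a)] With probability at least $1-10N^{-2}$, we have $\|\sum_{r\le t}e_r^{\mathrm{tiny}}\|_\calF\le40\eta$ for all $t$.
\item[(b)] Let $(\phi_r)$ be predictable vectors with entries in $[0,1]$, where $\phi_r$ is supported on the items that are medium in round $r$. With probability at least $1-120LN^{-2}$, we have $\|\sum_{r\le t}\phi_re_r\|_\calF\le480\eta L$ for all $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\theta=N^{-12}$ and let $\bar e_t$ be the restriction of $e_t$ to the items that are not heavy. If $\mu_0(x)\ge\theta$, then $\bar e_t(x)=0$ for all $t$. Otherwise the numbers $\sigma(x)\bar e_t(x)$ are the increments of $\mu_t(x)$ stopped on reaching $\theta$. This stopped martingale takes values in $[0,2\theta]$, so its squared increments have expected sum at most $2\theta\mu_0(x)$. Each $\bar e_t$ has at most $m$ nonzero entries, and the Cauchy--Schwarz inequality gives
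\[\E\sum_t\|\sigma\bar e_t\|_1^2\le2m\theta T\le N^{-8}.\]
Thus Lemma~\ref{lem:martingale} applies to every nonnegative martingale that starts at $w_0$ and whose increments are bounded coordinatewise by $|\bar e_t|$.

For $0<b\le\theta$, one such martingale is
\[u_t^b=w_0+\sum_{r\le t}e_r\one\{\mu_{r-1}<b\}.\]
It follows the weight of each item and freezes it once its importance reaches $b$. The choice $b=N^{-18}$ proves (a).

For (b), let $b$ be one of the $6L$ values $2^iN^{-18}$ with $0\le i<6L$, and define
\[\tilde u_t^b=u_t^b+\sum_{r\le t}\phi_re_r\one\{b\le\mu_{r-1}<2b\}.\]
An item $x$ changes weight at most once while its importance is in $[b,2b)$. If this happens in round $r$, then $u^b(x)$ is already frozen at the value $w_{r-1}(x)=|e_r(x)|$. So $\tilde u^b$ is also nonnegative, and Lemma~\ref{lem:martingale} applies to it. Except with probability $20N^{-2}$, we get $\|\tilde u_t^b-u_t^b\|_\calF\le80\eta$ for all $t$. Summing over $b$ proves (b).
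\end{proof}

It remains to control the total cost that a query places in the large rounds. This is where (H4) is used.

\begin{theorem}\label{thm:analysis}
Assume~\eqref{eq:assume}. For every input $w_0$, with probability at least $1-\delta$,
\[|f(w_t)-f(w_0)|\le2^{15}\eta'L\cdot f(w_0)\qquad\text{for all }t\text{ and all }f\in\calF.\]
\end{theorem}
\begin{proof}
Let $c_t(x)$ be the number of large rounds $r\le t$ with $x\in V_r$, and let $\psi_t=\min\{c_t/J,1\}\cdot\one_{G_t}$. This vector is predictable. It is supported on $V_t$, because an item that is not tiny remains so until it is deleted.

We work on the intersection of the following events:
\begin{itemize}
\item the conclusions (i)--(iii) of Lemma~\ref{lem:events};
\item the conclusion of Lemma~\ref{lem:light}(a);
\item the conclusion of Lemma~\ref{lem:light}(b), both for $\phi_r=\one_{V_r}\one\{r\text{ small}\}$ and for $\phi_r=\psi_r\one\{r\text{ small}\}$;
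\item $\|\chi_r\|_{v_r}\le\eta'$ and $\|\psi_r\chi_r\|_{v_r}\le\beta$ in every large round $r$.
\end{itemize}
By (H3), (H4), and predictability, the last event fails with probability at most $2N^{-15}$ times the expected number of large rounds, which is at most $2N^{-2}$. The total failure probability is at most $4/N+(12+240L)N^{-2}\le5/N\le\delta$.

The rest of the proof is deterministic. Fix a time $t$ and a query with $f(w_0)=1$. All sums below range over rounds $r\le t$. Define
\[A=\sum_{r\text{ large}}f(\one_{V_r}w_{r-1}).\]
By (iii), the items outside $V_r$ contribute at most $mN^{-18}\le N^{-15}$ to $f(v_r)$. By (i), these contributions total at most $1/N$ over all large rounds. Since $v_r=w_{r-1}$ on $V_r$,
\begin{equation}\label{eq:mass}
\sum_{r\text{ large}}f(v_r)\le A+1/N.
\end{equation}
The vectors $\one_{V_r}e_r$ and $\chi_rv_r$ agree on $V_r$. So for the same reason,
\[\sum_{r\text{ large}}|f(\one_{V_r}e_r)|\le\sum_{r\text{ large}}|f(\chi_rv_r)|+1/N\le\eta'A+2/N.\]
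Now write
\[w_t-w_0=\sum_re_r^{\mathrm{tiny}}+\sum_{r\text{ small}}\one_{V_r}e_r+\sum_{r\text{ large}}\one_{V_r}e_r.\]
Bounding the three sums in turn gives
\begin{equation}\label{eq:error}
|f(w_t)-1|\le40\eta+480\eta L+\eta'A+2/N\le\eta'A+500\eta L.
\end{equation}

To bound $A$, we weight each item by its counter. We have $c_rw_r-c_{r-1}w_{r-1}=(c_r-c_{r-1})w_{r-1}+c_re_r$, and (ii) implies $c_r\le J$ and $c_re_r=J\psi_re_r$. Summing over $r$,
\[Jf(w_t)\ge f(c_tw_t)=A+J\sum_rf(\psi_re_r).\]
The small rounds contribute at most $480\eta L\le1/2$ in absolute value to the last sum. In a large round $\psi_re_r=\psi_r\chi_rv_r$, so by~\eqref{eq:mass} the large rounds contribute at most $\beta(A+1/N)$. Since $J\beta\le1/2$, we get $A\le Jf(w_t)+J/2+(A+1/N)/2$, and hence
\[A\le2J(f(w_t)+1).\]
Let $d=|f(w_t)-1|$. Substituting into~\eqref{eq:error} gives $d\le2J\eta'(2+d)+500\eta L$. Since $2J\eta'\le1/2$, we conclude that $d\le8J\eta'+1000\eta L\le2^{15}\eta'L$.
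\end{proof}

\subsection{Putting Things Together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:fingerprint} and~\ref{lem:halving}, the family is $(s,\eta)$-compressible and has a halving scheme that satisfies~\eqref{eq:assume} with $m=O(sL^7)$ and $\eta'=3\eta$. Algorithm~\ref{alg:main} then stores $O(M)=O(sL^8)$ items. Once all items have been inserted and all buffers merged, the final buffer is the vector $w_t$. By Theorem~\ref{thm:analysis}, it is an $O(\eta L)$-coreset with probability at least $1-\delta$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:poly} and~\ref{cor:apps}]
Let $\Lambda=\log_2\frac{D}{\eps\delta}$ and $\eta=c'\eps\Lambda^{-6}$, and take $s=\lceil D\eta^{-r}\log^r(D/\eta)\rceil$. Then $L=O_r(\Lambda+\log(1/c'))$. For a small enough constant $c'$, Theorem~\ref{thm:main} applies and its error is at most $\eps$. The space is $D\eps^{-r}\poly(\Lambda)$, which proves Corollary~\ref{cor:poly}.

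Corollary~\ref{cor:apps} follows by substituting the cited bounds. A bound for unweighted multisets that does not depend on their size extends to weighted sets: round the weights to rationals and duplicate the items. For item 6, use the constant query $1$ together with the queries $x\mapsto1+e^{-\|x-y\|^2}$. Relative error for this family is equivalent, up to a constant factor, to additive error for the density.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:efficient}]
Apply Theorem~\ref{thm:analysis} to the scheme of Lemma~\ref{lem:halving:sampling}, with $(3s,3\eta)$ in place of $(s,\eta)$. This does not change $L$. We obtain $M=O(sL)$ and error $O(\eta L^{3/2})$.

It remains to compute $\pi_w$, which we do by a standard use of the ellipsoid method~\cite{GLS88}. For this scheme $\kappa_a(x)\in\{0,1/2\}$, so the vectors $d_a$ in Lemma~\ref{lem:fair} have integer entries with $O(mL)$ bits. Consider the system
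\[p\ge\one,\qquad\langle p,d_a\rangle\ge1\quad\text{for all moves }a.\]
Given any $p\ge\one$, the proof of Lemma~\ref{lem:fair} finds a violated constraint with one oracle call. The ellipsoid method therefore produces, in $\poly(M)$ steps, a list of $\poly(M)$ moves whose constraints are already infeasible together with $p\ge\one$.

By scaling, every $p>0$ has $\langle p,d_a\rangle\le0$ for some move on this list. The minimax theorem then gives a valid $\pi_w$ supported on the list, and we find it by linear programming. Finally, an insertion or merge needs at most $M$ deletions, and hence $O(mM)$ rounds in expectation.
\end{proof}

We close with correctness at all times. Let $X_i$ denote the first $i$ items of a stream. Following~\cite{CWZ23}, the \emph{online sensitivity} $o_i$ of the $i$-th item is its sensitivity in $X_i$.

\begin{corollary}\label{cor:alltimes}
Suppose that $\sum_io_i\le\Gamma$. Run the algorithm of Theorem~\ref{thm:main} or Theorem~\ref{thm:efficient} with $\delta/(2\Gamma+1)$ in place of $\delta$. Then with probability at least $1-\delta$, the buffer is a coreset of the current prefix at all times, with at most twice the error given by that theorem.
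\end{corollary}
\begin{proof}
Partition the stream greedily into maximal intervals $[i,j]$ with $o_{i+1}+\cdots+o_j\le1/2$. There are at most $2\Gamma+1$ of them. Since $f(X_{h-1})\ge(1-o_h)f(X_h)$, we have $f(X_h)\ge f(X_j)/2$ for all $h\in[i,j]$ and all $f$.

For each interval, apply Theorem~\ref{thm:analysis} to the input $X_j$, and let $\eps$ be the resulting error. When the $h$-th item has been processed, $w_t-w_0$ equals the buffer minus $X_h$. The error at that time is therefore at most $\eps f(X_j)\le2\eps f(X_h)$. A union bound over the intervals completes the proof.
\end{proof}

For $(k,z)$-clustering of $n$ points in $[\Delta]^d$ with constant $z$, one can take $\Gamma=O(k\log^2(nd\Delta))$ by \cite[Theorem 1.3]{CWZ23}. Correctness at all times thus multiplies the first bound of Corollary~\ref{cor:apps} by only $\poly(\log\log(nd\Delta))$.

\end{document}
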